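\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\title{Global dynamics of semi-Siegel H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the dynamics of most strongly dissipative quadratic H\'enon maps with a Siegel disk of bounded type. For a set of Jacobians of density one at the origin, the Julia set is connected and is the closure of the saddle cycles, the Siegel cylinder is the only non-escaping Fatou component, and the forward Julia set has zero volume.

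By contrast, for the golden-mean rotation number a topologically generic map in the same family is known to have infinitely many sinks.
\end{abstract}
\maketitle

\section{Introduction}

Fix an irrational number $\theta$ of bounded type, and put $\lambda=e^{2\pi i\theta}$ and $p(x)=\lambda x+x^2$. Up to affine conjugacy, the quadratic H\'enon maps having a fixed point with eigenvalue $\lambda$ form the family
\[
H(x,y)=H_b(x,y)=(P(x)-by,\,x),\qquad P(x)=p(x)+\frac b\lambda\,x,\qquad b\ne0 .
\]
The parameter $b$ is the Jacobian, and the eigenvalues at the origin are $\lambda$ and $b/\lambda$. Write $K^+$ and $K^-$ for the sets of points with bounded forward and backward orbits, and put $J^\pm=\partial K^\pm$ and $J=J^+\cap J^-$. The closure $J^*$ of the set of saddle periodic points is contained in $J$.

For $|b|<1$ the origin is linearizable. There is a maximal holomorphic disk $\Phi:\D\to\C^2$ with $\Phi(0)=0$ and $H(\Phi(u))=\Phi(\lambda u)$. Its image $\Delta$ is the \emph{Siegel disk}. The stable set $\Omega$ of $\Delta$ is the \emph{Siegel cylinder}, a component of the interior of $K^+$ (see \cite{BS2}). Our main result says that, for most small $b$, the cylinder accounts for almost every bounded orbit.

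\begin{thmx}\label{A}
For every $\theta$ of bounded type there are $\alpha>0$ and a set $\mathcal T\subset\C$ with
\[
\operatorname{area}\big(\{|b|<\beta\}\setminus\mathcal T\big)=O(\beta^{2+\alpha})\qquad(\beta\to0)
\]
such that the following hold for all $b\in\mathcal T$:
\begin{itemize}
\item[(I)] $J$ is connected;
\item[(II)] $\operatorname{int}K^+=\Omega$, so that there are no sinks and no wandering domains;
\item[(III)] $J^+$ has zero volume;
\item[(IV)] $J=J^*$, and every periodic point other than the origin is a saddle.
\end{itemize}
\end{thmx}

The proof needs a precise picture of $\partial\Delta$. This part of it applies to all small Jacobians.

\begin{thmx}\label{B}
If $|b|$ is small, then $\Phi$ extends to a bi-H\"older embedding of $\overline\D$. The Jordan curve $\partial\Delta$ contains a point $\bc$ with a vector $\be\neq0$ such that
\[
|DH^{n}(\bc)\be|\le(Cn)^C|b|^{n-1}\quad\text{and}\quad |DH^{-n}(\bc)\be|\le(Cn)^C\qquad(n\ge1).
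\]
\end{thmx}

Gaidashev, Radu and Yampolsky \cite{GRY} proved that $\partial\Delta$ is a Jordan curve when $\theta$ is the golden mean and $b$ is small. For other eventually periodic $\theta$ their result is conditional on hyperbolicity of renormalization (compare \cite{DLS}). The geometry of the golden-mean curve was studied further in \cite{YY1,Y}.

On the global side, Yampolsky and Yang \cite{YY2} showed that in the golden-mean family a dense $G_\delta$ set of small $b$ gives infinitely many sinks, and a dense set gives a disconnected Julia set. The exceptional set in Theorem~\ref{A} therefore cannot be removed, and the theorem shows that both phenomena have density zero at $b=0$.

Conclusions like (II) and (IV) were known for perturbations of hyperbolic polynomials \cite{HOV}, for strongly dissipative semi-parabolic maps \cite{RT}, and more generally for substantially dissipative maps with a dominated splitting \cite{LP}. Here the critical point $\bc$ rules out a dominated splitting. Statement (III) is the two-dimensional counterpart of Petersen's theorem \cite{Pet} that the Julia set of $p$ has zero area. We do not obtain a topological model of $J$, and we say nothing about Jacobians that are not small.

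We do not use renormalization. In \S\ref{s:approx} we approximate $H$ near $\overline\Delta$, with exponentially small errors, by one-dimensional maps quasiconformally conjugate to $p$. In \S\ref{s:curve} this yields Theorem~\ref{B} and a cusp-shaped \emph{critical zone} $\cZ$ with vertex $\bc$, where unstable manifolds fold. Roughly speaking, $b$ is \emph{tame} if every point of $\cZ\setminus\{\bc\}$ with a long bounded past falls into $\Omega$; the exact condition is Definition~\ref{d:tame}. We then establish a conditional statement.

\begin{thmx}\label{C}
If $b$ is small and tame, then {\rm(I)--(IV)} hold.
\end{thmx}

Theorem~\ref{A} follows from Theorem~\ref{C} and the next estimate, proved in \S\ref{s:tame}.

\medskip\noindent
{\bf Abundance of tame parameters.} \emph{The non-tame parameters in $\{|b|<\beta\}$ lie in a set of area $O(\beta^{2+\alpha})$.}
\medskip

Several ideas come from earlier work. Most of $\cZ$ lies in $\Omega$ because of McMullen's theorem \cite{Mc} that Siegel boundaries consist of deep points; \S\ref{s:1d} is a quantitative form of his argument. Excluding parameters to control a Cantor set of critical points goes back to Benedicks and Carleson \cite{BC}. Our way of detecting critical points is in the spirit of \cite{PRH,CLPY}. Playing powers of the Jacobian against one-dimensional scaling is the mechanism of \cite{Y,YY2}. The surgery in \S\ref{s:surgery} uses Shishikura's principle \cite{Sh}, and the use of entire functions of finite order follows \cite{BS6,DL}.

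\section{Bubbles of one-dimensional Siegel maps}\label{s:1d}

Throughout, $C$ and $\kappa$ denote large and small positive constants that depend only on $\theta$ and may change from line to line. We use the maximum norm on $\C^2$.

Let $D$ be the Siegel disk of $p$, let $c=-\lambda/2$, and let $D'=2c-D$ be the other component of $p^{-1}(D)$. By the theorem of Douady, Ghys, Herman and \'Swi\c atek (see \cite{Pet}), $\partial D$ is a quasicircle through $c$. Fix a quasiconformal homeomorphism $h_0$ of $\C$ that maps $\D$ conformally onto $D$, with $h_0(0)=0$ and $h_0(1)=c$. Put $F=h_0^{-1}\circ p\circ h_0$. Then $F(u)=\lambda u$ on $\overline\D$, and the iterates of $F$ are uniformly quasiregular. Since $\theta$ is of bounded type, any $n$ consecutive powers of $\lambda$ are $\kappa/n$-separated and $C/n$-dense in the circle.

A smooth map $g$ is \emph{admissible} if:
\begin{itemize}
\item $g=\varphi\circ p\circ\varphi^{-1}$, where $\varphi$ is $2$-quasiconformal, conformal on $D$, and fixes $0$;
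\item $g$ is holomorphic near the closure of $D_g=\varphi(D)$;
\item $g$ is $\frac1{100}$-close to $p$ in the $C^3$ norm on $\{|x|\le10\}$.
\end{itemize}
The maps $h=\varphi\circ h_0$ are uniformly quasisymmetric, and uniformly bi-H\"older on bounded sets. When $g$ is understood, we write $c_n=h(\lambda^n)$, $c=c_0$, and
\[
N(t)=D_g\cup\bigcup_{|u|=1}B\big(h(u),|h(u)-h((1-t)u)|\big).
\]
This set lies between $h(\{|u|<1+\kappa t\})$ and $h(\{|u|<1+Ct\})$.

\begin{lem}\label{l:drift}
Let $t$ be small, let $g$ be admissible and holomorphic on $N(Ct)$, and let $1\le n\le\kappa/t$. For $x\in N(t)$ we have $g^n(x)\in N(Ct)$ and
\[
t^C\min_{0\le j<n}|g^j(x)-c|\le|(g^n)'(x)|\le t^{-C}.
\]
For $\delta\le t^C$, the set $\{x\in N(t):|g^n(x)-c|<\delta\}$ is a univalent pullback of $B(c,\delta)$ containing $c_{-n}$. These sets are disjoint for $0\le n\le\kappa/t$.
\end{lem}

\begin{proof}
On $h(\{|u|<1-t\})$ apply Koebe's theorem to $h$. Now let $|a|=1$ and $B=B(\lambda^na,Lt)$, with $L$ a large constant. If $\kappa$ is small, then $2B$ contains at most one of $1,\lambda,\dots,\lambda^n$. So $F^n$ has degree at most two on the component of $F^{-n}(2B)$ containing $a$, and degree one if $1\in2B$.

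Let $U\ni a$ be the component of $F^{-n}(B)$. Up to uniformly quasiconformal coordinate changes, our map is $z$ or $z^2$ on a disk. By the distortion theorems, $U\supset B(a,\kappa\diam U)$, and after rescaling $U$ and $B$ to unit size, $F^n$ distorts diameters of connected sets by at most a fixed power. As $F^n$ is an isometry on the circle, $\diam U\asymp Lt$. Thus $U\supset B(a,Ct)$ for large $L$. All the claims follow by applying Koebe's theorem to $g^n$ on $h(U)$.
\end{proof}

For an orbit $x_0,\dots,x_n$ in $\{|x|\le10\}\setminus\partial D_g$ put
\[
r_i=\dist(x_i,\partial D_g),\qquad t(x_i)=|h^{-1}(x_i)|-1,\qquad \Lambda=|(g^n)'(x_0)|\,r_0/r_n .
\]

\begin{lem}\label{l:exp}
Suppose that $g=p$, or that the orbit lies in $N(t)$ and $g$ is holomorphic on $N(Ct)$. Then $\Lambda\ge\kappa$. If the orbit avoids $\overline{D_g}$, then also
\[
(C\Lambda)^{-C}\le t(x_i)/t(x_0)\le(C\Lambda)^C\quad(i\le n),\qquad n\le(C\Lambda)^C/t(x_0).
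\]
\end{lem}

\begin{proof}
The disk $B(x_n,r_n)$ pulls back univalently, and its pullbacks avoid $\partial D_g$. By Koebe's theorem, $r_0/\Lambda$ is comparable to the diameter of the pullback of $B(x_n,r_n/4)$. By quasisymmetry it is enough to treat $g=p$, and then $\Lambda\ge1/4$.

First we locate bubbles on all scales. Given $|a|=1$ and a small $t$, choose $j\le C/t$ with $|\lambda^{-j}-a|\le t$. For $i\le j$, the branch of $F^{-i}$ with $1\mapsto\lambda^{-i}$ is uniformly quasiconformal on $B(1,\kappa t)$ and isometric on the circle. That disk contains a disk of comparable size in the quasidisk $h_0^{-1}(D')$. Hence:
\begin{equation}\label{e:bubble}
\parbox{.84\textwidth}{$B(a,Ct)$ contains a disk of radius $\kappa t$ which, with its first $j$ images, lies at distance $\asymp t$ from $\D$, the last image being well inside $h_0^{-1}(D')$.}
\end{equation}
For $t$ of order one this holds with $j=0$.

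Up to a bounded factor, $\Lambda$ is the derivative of $p^n$ in the hyperbolic metric of $\C\setminus\overline D$, which $p$ expands. Cut the orbit into blocks. A block starting at a point with $t(x)=t$ has length $\max(1,\lfloor\kappa/t\rfloor)$. By \eqref{e:bubble}, $x$ is at bounded hyperbolic distance from a point that enters $D$ within the block. By the Schwarz lemma each complete block expands by $1+\kappa$, so there are at most $C\log(C\Lambda)$ blocks.

Suppose that $t$ changes to $t'$ within a block. The proof of Lemma~\ref{l:drift} gives $t'\le Ct$, and its distortion estimate shows that the expansion is at least $\kappa(t/t')^\kappa$. Multiplying over the blocks bounds $t(x_i)/t(x_0)$. Adding their lengths bounds $n$.
\end{proof}

A disk $B$ of radius at least $\delta$ is \emph{$\delta$-captured} if, for some $n\le1/\delta$, we have $g^n(B)\subset D_g$ and $\dist(g^i(B),\partial D_g)\ge\delta$ for all $i\le n$.

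\begin{lem}\label{l:capture}
There is $\eta>0$ with the following property. Let $g$ be admissible, $\varrho\le d\le20$, and $\dist(x,\partial D_g)\le d$. Assume that $x$ has a bounded orbit, or that $d$ is small and $\varrho\ge d^{1+\eta}$. Then $B(x,\varrho)$ contains a $(\kappa\varrho)^C$-captured disk of radius $\kappa\varrho$.

In the second case, if $B(x,d)\subset N(t)$, then the orbit of this disk stays in $N((Cd/\varrho)^Ct)$. In particular it stays in $N(d^\kappa)$.
\end{lem}

\begin{proof}
By quasisymmetry we may take $g=p$. If $B(x,\varrho/2)$ meets $\overline D$, we find the disk inside the quasidisk $D$.

Otherwise put $\varrho_i=\varrho|(p^i)'(x)|$ and fix a large constant $L$. Let $n$ be the last time up to which $x_i\notin\overline D$ and $\varrho_i\le Lr_i$. Up to this time $\Lambda\le Ld/\varrho$. So Lemma~\ref{l:exp} gives the required bounds on $n$, $r_i$ and $t(x_i)$, and the orbit does not escape.

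Let $r'=\dist(x_n,D\cup D')$. Koebe's theorem gives $r_{n+1}\ge|p'(x_n)|r'/4$, so $r'\le4\varrho_n/L$ by the choice of $n$. If $r'<r_n/4$, then $B(x_n,r_n/2)$ contains a disk well inside $D'$, of radius $\asymp\varrho_n/L$ and at distance $O(\varrho_n/L)$ from $x_n$. If $r'\ge r_n/4$, then $r_n\asymp\varrho_n/L$, and \eqref{e:bubble} provides a captured disk of this size at bounded hyperbolic distance from $x_n$. In both cases the disk pulls back along the orbit, with bounded distortion, into $B(x,C\varrho/L)\subset B(x,\varrho)$.
\end{proof}

We decrease $\eta$ so that in Lemma~\ref{l:exp}, for small $\delta$, the bounds $r_0\le\delta^{1/2}$ and $\Lambda\le\delta^{-2\eta}$ imply $r_i\le\delta^{2\eta}$. We put $\nu=\eta^2/100$.

\section{Approximation by one-dimensional maps}\label{s:approx}

\subsection{Attraction to an almost invariant curve}

\begin{lem}\label{l:attr}
Let $|b|<1/10$ and let $Q$ be large. Let $\gamma_n:B(0,1/Q)\to\C^2$, $0\le n\le L$, be holomorphic maps bounded by $C$, with
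\[
|\gamma_n'(0)|\ge1/Q,\qquad|H\circ\gamma_n-\gamma_{n+1}|\le\eps,\qquad L\eps\le Q^{-C}.
\]
We allow $L=\infty$ if $\eps=0$. Then there is a holomorphic function $\pi$ on $B(\gamma_0(0),Q^{-C})$ such that, with $d=|z-\gamma_0(0)|$,
\[
|\pi(z)|\le Q^C(d+L\eps),\qquad|H^nz-\gamma_n(\pi(z))|\le Q^C\big((2|b|+Q^Cd)^nd+L\eps\big).
\]
\end{lem}

\begin{proof}
Choose $f_n\perp\gamma_n'(0)$ with $\det(\gamma_n'(0),f_n)=1$. Use $(t,y)\mapsto\gamma_n(t)+yf_n$ as coordinates on bidisks of radius $Q^{-C}$. Since $\det DH=b$, the map $H$ takes the form
\[
t'=t+O(Q^C(|y|+\eps)),\qquad y'=by\,(1+O(Q^C|t|))+O(Q^C(|y|^2+\eps)).
\]
By induction $|y_n|\le(2|b|+Q^Cd)^n|y_0|+Q^C\eps$, and the orbit stays in the bidisks. Let $\pi$ be the $t$-coordinate at time $L$, or its limit if $L=\infty$.
\end{proof}

\subsection{The approximating sequence}
In the rest of this section, $m$ is a power of two and $Q$ stands for any quantity of the form $(Cm)^C$.

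\begin{prop}\label{p:kam}
Let $\beta_0$ be small. There are numbers $t_m=t_1m^{-C}$ and $\beta_0^m\le\eps_m\le(C\beta_0)^m$, with $t_1$ depending only on $\theta$, for which the following holds. For $|b|<\beta_0(1+1/m)/2$ there are admissible maps $g_m$ and uniformly bounded maps $\gamma_m:N(t_m)\to\C^2$, both holomorphic in $(b,x)$ for $x\in N(t_m)$, such that:
\begin{itemize}
\item[(i)] $|H\circ\gamma_m-\gamma_m\circ g_m|\le\eps_m$ wherever both terms are defined;
\item[(ii)] $\|g_{2m}-g_m\|_{C^3(|x|\le10)}$ and $\|\gamma_{2m}-\gamma_m\circ g_m^m\|_{C^1}$ are at most $\eps_m^{1/2}$, and $|h_{2m}-h_m|\le\eps_m^{1/5}$ on $\overline\D$;
\item[(iii)] $g_1=p$ and $\gamma_1(x)=(p(x),x)$, and at $b=0$ we have $g_m=p$ and $\gamma_m=\gamma_1\circ p^{m-1}$;
\item[(iv)] $\varphi_m(x)$ is holomorphic in $b$ whenever the $p$-orbit of $x$ stays in $N(\kappa t_m)$ and enters $\overline D$.
\end{itemize}
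\end{prop}

For $m=1$, statement (i) holds on all of $\{|x|\le10\}$. The proof is by induction, and uses the following lemma at the current stage. We drop the index from $g_m,\gamma_m,\eps_m$.

\begin{lem}\label{l:shadow}
Let $\eps^\kappa\le\delta\le t_m$. Let $\zeta_0,\dots,\zeta_n$, $n\le1/\delta$, be a $g$-orbit in $N(\kappa t_m)$, or in $\{|x|\le9\}$ if $m=1$. Suppose that $T_i=|(g^i)'(\zeta_0)|\in[\delta,1/\delta]$ for $i\le n$. Then for $i\le n-m-C\log(1/\delta)$:
\begin{itemize}
\item[(a)] $|\gamma'(\zeta_i)|\ge\delta^C$;
\item[(b)] $|H^iz-\gamma(\zeta_i)|\le\delta^{-C}(|z-\gamma(\zeta_0)|+\eps)$ whenever $|z-\gamma(\zeta_0)|\le\delta^C$.
\end{itemize}
If $m\le\log(1/\delta)$, then {\rm(b)} holds for all $i\le n+1$.
\end{lem}

\begin{proof}
We use a Pliss time. Let $l=\lceil2\log(1/\delta)\rceil+1$, and let $i'$ maximize $i'+\log T_{i'}$ on $[i,i+m+l]$. Then $i'\ge i+m$, and $T_{i'}/T_{i'-j}\ge e^{-j}$ for $j\le m$. Differentiate the identity
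\[
\gamma_m-\gamma_1\circ g^{m-1}=\sum_{m'<m}(\gamma_{2m'}-\gamma_{m'}\circ g^{m'})\circ g^{m-2m'}
\]
at $\zeta=\zeta_{i'-m+1}$. By (ii),
\[
\Big|\frac{\gamma_m'(\zeta)}{(g^{m-1})'(\zeta)}-\gamma_1'(\zeta_{i'})\Big|\le\sum_{m'<m}C^{m'}\eps_{m'}^{1/2}\le\frac12 .
\]
As $|\gamma_1'|\ge1$, we get $|\gamma'(\zeta)|\ge\delta^2/2$. The point $\zeta$ comes at most $l+1$ steps after $\zeta_i$, so differentiating (i) along these steps gives (a).

For (b), apply Lemma~\ref{l:attr} to the disks $t\mapsto\gamma(g^i(\zeta_0+t))$, $|t|<\delta^C$. For the remaining steps use the Lipschitz constant of $H$.
\end{proof}

\subsection{The inductive step: correcting the curve}\label{s:newton}
We work on $N(t)$ with $t=\kappa t_m$. We shall divide $t$ by a constant, and shrink the parameter disk by $\kappa\beta_0/m$, a bounded number of times. By Cauchy's estimates in $(b/\beta_0,x)$, all bounds below then hold with a fixed number of derivatives.

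Fix $\delta=t^C$ and $n_*=\lceil2m+C\log(1/\delta)\rceil$. If $t_1$ is small, then $3n_*\le\kappa/t$. Let $B_j\subset B_j^+$ be the pullbacks of $B(c,\delta)\subset B(c,4\delta)$ to $c_{-j}$. For $\zeta\in N(t)$ and $i\le n_*$ we have
\begin{equation}\label{e:short}
|H^iz-\gamma(g^i\zeta)|\le Q(|z-\gamma(\zeta)|+\eps)\qquad\text{if }|z-\gamma(\zeta)|\le1/Q .
\end{equation}
Outside the disks $B_j$, $j\le3n_*$, this follows from Lemmas~\ref{l:drift} and~\ref{l:shadow}. Inside them it follows from the maximum principle, with $z-\gamma(\zeta)$ kept fixed.

Put $\Gamma=H^m\circ\gamma=\gamma\circ g^m+O(Q\eps)$ and $E=H\circ\Gamma-\Gamma\circ g$. By Lemma~\ref{l:shadow}(a), $|\Gamma'|\ge1/Q$ outside $B_0\cup\dots\cup B_{n_*-1}$, and in particular on $g(B_0^+)$. We have $E=O(Q\eps)$. Since $\det DH^m=b^m$ and $|b|^m\le\eps$,
\[
\det(\Gamma'\circ g,E)=O(Q\eps^2).
\]
We shall find holomorphic $Y$ and $\psi$, of size $O(Q\eps)$, with
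\begin{equation}\label{e:lin}
E+DH(\Gamma)Y-Y\circ g-\psi\cdot\Gamma'\circ g=O(Q\eps^2).
\end{equation}

\emph{A smooth solution.} Define $Y_j$ on $B_j^+$ by $Y_{n_*}=0$ and $Y_{j-1}\circ g=DH(\Gamma)Y_j+E$. By \eqref{e:short}, $Y_j=O(Q\eps)$. Since $g'\cdot\Gamma'\circ g=DH(\Gamma)\Gamma'+O(Q\eps)$,
\[
\det(\Gamma',Y_{j-1})\circ g=(b/g')\det(\Gamma',Y_j)+O(Q\eps^2).
\]
By Lemma~\ref{l:drift} all these determinants are $O(Q\eps^2)$. The same bound holds for $\det(\Gamma'\circ g,DH(\Gamma)Y_0)$ near $\partial B_0^+$, and hence on $B_0^+$.

Let $\chi$ be a cutoff equal to $1$ on $B(c,2\delta)$ and supported in $B(c,3\delta)$. Put $\chi_j=\chi\circ g^j$ on $B_j^+$, and
\[
\tilde Y=\sum\chi_jY_j,\qquad R=E+DH(\Gamma)\tilde Y-\tilde Y\circ g .
\]
Then $R=(1-\chi_j)E$ on $B_j^+$ for $1\le j\le n_*$. So $|\Gamma'\circ g|\ge1/Q$ on the support of $R$, and $|\Gamma'|\ge1/Q$ on the support of $\db\tilde Y$. Here $\db$ acts on both $b/\beta_0$ and $x$. Orthogonal projection gives a smooth function $\tilde\psi$ and a smooth $(0,1)$-form $a$, both $O(Q\eps)$, with
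\[
R=\tilde\psi\cdot\Gamma'\circ g+O(Q\eps^2),\qquad\db\tilde Y=a\,\Gamma'+O(Q\eps^2).
\]
It follows that $\db a=O(Q\eps^2)$. Let $\vartheta$ be the Cauchy transform in $x$ of the $d\bar x$-coefficient of $a$. As $a$ has compact support in $x$, we get $\db\vartheta=a+O(Q\eps^2)$. The pair
\[
Y=\tilde Y-\vartheta\,\Gamma',\qquad\psi=\tilde\psi+\vartheta\circ g-g'\vartheta
\]
solves \eqref{e:lin}, and $\db Y=O(Q\eps^2)$.

We also have $\db\psi=O(Q\eps^2)$. Where $|\Gamma'\circ g|\ge1/Q$, this follows by applying $\db$ to \eqref{e:lin}. On $B_1,\dots,B_{n_*}$ it holds because $\tilde\psi$, $a$ and the pullback of $a$ by $g$ vanish there.

\emph{A holomorphic solution.} We need a contour that moves holomorphically. Fix a large constant $A_0$, and take a chain of disks of radius $t/A_0$, with comparable spacing, around the circle $|u|=1+t$. By Lemma~\ref{l:capture} for $p$, the $h_0$-image of each contains a captured disk of comparable size. After decreasing $t$, their orbits stay in $N(\kappa t_m)$. Let $a_i(b)$ be the $\varphi_m$-images of their centers. These are holomorphic in $b$ by (iv). By quasisymmetry there are radii $\varrho_i\ge1/Q$ such that $B(a_i,2\varrho_i)$ is $1/Q$-captured and
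\begin{equation}\label{e:polygon}
|a_{i+1}-a_i|\le C\varrho_i,\qquad\dist(a_i,N(\kappa t))\ge\kappa A_0^\kappa\varrho_i ,
\end{equation}
with $C,\kappa$ independent of $A_0$. The closed polygon with vertices $a_i$ lies in $N(Ct)$ and winds once around $N(\kappa t)$.

The inequalities $|x-a_i(b)|>2|a_{i+1}(b)-a_i(b)|$ define a pseudoconvex open set. The part of it where the winding number is one is a union of its components, with fibers between $N(\kappa t)$ and $N(Ct)$. H\"ormander's $L^2$ estimate on this bounded set \cite{Hor}, followed by interior estimates, makes $Y$ and $\psi$ holomorphic at the cost of a change $O(Q\eps^2)$. The construction is linear in $E$, and $E=0$ at $b=0$. Applying it to $\beta_0E/b$, we may assume that $Y$ and $\psi$ vanish at $b=0$.

The pair $(\Gamma+Y,\,g+\psi)$ satisfies (i) with error $O(Q\eps^2)$. Translate $x$ by $O(Q\eps)$ so that $g+\psi$ fixes $0$. Then $(\Gamma+Y)(0)=O(Q\eps^2)$, and $(\Gamma+Y)'(0)$ is an approximate eigenvector of $DH(0)$ of norm at least $1/Q$. Hence $\psi'(0)=O(Q\eps^2)$. We put $\gamma_{2m}=\Gamma+Y$.

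\subsection{The inductive step: surgery}\label{s:surgery}
It remains to replace $g+\psi$ by an admissible map. Take a polygon as in \eqref{e:polygon} inside the domain of $\psi$, and write $\psi$ as a Cauchy integral over it. On the edge starting at $a_i$, replace the kernel $1/(x'-x)$ by
\[
-\sum_{j<k}\frac{(x'-a_i)^j}{(x-a_i)^{j+1}} .
\]
This edge contributes a rational function $R_i$, holomorphic in $b$, with its only pole at $a_i$. By \eqref{e:polygon},
\[
|R_i|\le C^kQ\eps\ \text{ off }B(a_i,\varrho_i/2),\qquad\Big|\psi-\sum R_i\Big|\le(CA_0^{-\kappa})^kQ\eps\ \text{ on }N(\kappa t).
\]
Choose $k$ with $C^k\asymp\eps^{-1/4}$. If $A_0$ is large enough, the second bound is $O(Q\eps^2)$.

Cut off each $R_i$ smoothly inside the \emph{core} $\overline{B(a_i,\varrho_i)}$, add these functions, and subtract the $1$-jet of the sum at $0$. The result $U$ is holomorphic off the cores. It has $C^3$ norm at most $\eps^{1/2}$ on $\{|x|\le10\}$, and $U=\psi+O(Q\eps^2)$ on $N(\kappa t)$. We put $g_{2m}=g+U$.

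We claim that $G=g+\sigma U$ is admissible for all $|\sigma|\le\eps^{-1/4}$. It is a quasiregular map of degree two. We use the following consequence of the KAM proof of Siegel's theorem \cite[II.6]{CG}. If a holomorphic map on $\{|u|<1-\delta\}$ fixes $0$ with multiplier $\lambda$ and is $\kappa\delta^C$-close to the rotation, then its orbits starting in $\{|u|<1-3\delta\}$ stay in $\{|u|<1-2\delta\}$.

Consider a core created at a stage $m'\le m$, and let $Q'=(Cm')^C$. Under $g_{m'}$ it lands in $D_{g_{m'}}$ at depth at least $1/Q'$ within $Q'$ steps. Derivatives along the way lie between $1/Q'$ and $Q'$, by Cauchy's estimate and Lemma~\ref{l:exp}. The map $G$ is $O(\eps_{m'}^{1/4})$-close to $g_{m'}$. By (ii) it is holomorphic on the part of $D_{g_{m'}}$ at depth more than $\eps_{m'}^\kappa$. So under $G$ the core lands in the same way, and then stays away from all cores forever.

Thus every $G$-orbit visits the cores of stage $m'$ at most $Q'$ times, and the dilatation there is $O(Q'\eps_{m'}^{1/4})$. The total dilatation along any orbit is small. Pulling back the standard structure by high iterates gives an invariant Beltrami form, and straightening it conjugates $G$ to a quadratic polynomial with multiplier $\lambda$, that is, to $p$. Points of $\overline{D_G}$ are recurrent, so they avoid the cores. This proves the claim.

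The points $h_G(\lambda^n)=G^n(c)$ are holomorphic in $(b,\sigma)$. By equicontinuity and Cauchy's formula, so is $h_G$ on $\overline\D$. The Schwarz lemma in $\sigma$ now gives the last estimate in (ii). In particular the new neighborhood $N(t_{2m})$, with $t_{2m}=\kappa t_m$, lies in the region where all our estimates hold.

Two straightenings of $G$ agree on $\overline D$, and hence by lifting on every $p^{-n}(\overline D)$. By compactness, $\varphi_{2m}(x)$ is therefore continuous in $b$ for $x$ in these sets. For $x$ as in (iv) it solves the holomorphic equation $g_{2m}^n(\varphi_{2m}(x))=\varphi_{2m}(p^n(x))$, so it is holomorphic.

Finally, the recursion $\eps_1=C\beta_0$, $\eps_{2m}=Q\eps_m^2$ gives $\eps_m\le(C\beta_0)^m$. This proves Proposition~\ref{p:kam}.\qed

\section{The invariant curve and its critical point}\label{s:curve}

Four more constants will be used: a small $\tau$, a large $A$, and small $\beta_0$ and $\beta_1$. They are chosen in this order, each sufficiently extreme in terms of the earlier ones. From now on $|b|<\beta_1$, although holomorphic dependence on $b$ holds on $\{|b|<\beta_0/2\}$. Let $V=\{|x|,|y|\le4\}$. The set $K^+\cap K^-$ lies in $\{|x|,|y|\le3\}$, every orbit in $K^+$ eventually stays in $V$, and $K^-\cap V$ is backward invariant.

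\subsection{Proof of Theorem~\ref{B}}
By Proposition~\ref{p:kam}, the maps $\gamma_m(h_m(\lambda^{-m}u))$ converge on $\overline\D$, with error $O(\eps_m^\kappa)$. We denote the limit by $\Phi$ and put $\Delta=\Phi(\D)$; maximality is checked below. The map $\Phi$ is holomorphic in $b$ and in $u\in\D$, and
\[
H(\Phi(u))=\Phi(\lambda u),\qquad\Phi(0)=0,\qquad|\Phi'(0)|\ge\kappa .
\]
It is H\"older, because $|\gamma_m'|\le(Cm)^C$. By \eqref{e:short} with $m\asymp n$,
\begin{equation}\label{e:lip}
H^n\text{ is }(Cn)^C\text{-Lipschitz on balls of radius }(Cn)^{-C}\text{ centered on }\overline\Delta .
\end{equation}

Suppose that $|u'|\le|u|$ and $|\Phi(u)-\Phi(u')|\le\delta$. Apply \eqref{e:lip} for $n\le\delta^{-\kappa}$ and use H\"older continuity. This gives $|\Phi(\zeta)-\Phi(\zeta u'/u)|\le C\delta^\kappa$ on the whole circle $|\zeta|=|u|$. Cauchy's estimate at $0$ yields $|u-u'|\le C\delta^\kappa$. So $\Phi$ is a bi-H\"older embedding.

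In the same way, $|\Phi'(u)|\ge(\kappa\delta)^C$ when $|u|\le1-\delta$. Otherwise \eqref{e:lip} for $n\le(\kappa\delta)^{-3}$, together with $|\Phi''|\le C\delta^{-2}$, would make $|\Phi'|$ smaller than $|\Phi'(0)|$ on a whole circle. Lemma~\ref{l:attr} with $\eps=0$ now shows:
\begin{equation}\label{e:tube}
\parbox{.84\textwidth}{if $|u|\le1-\delta$ and $|z-\Phi(u)|\le(\kappa\delta)^C$, then $z\in\Omega$, and its orbit stays within $(\kappa\delta)^{-C}|z-\Phi(u)|$ of $\Delta$.}
\end{equation}

Write $\bc_n=\Phi(\lambda^n)=(\hat c_n,\hat c_{n-1})$ and $\bc=\bc_0$. Then
\begin{equation}\label{e:sep}
|\bc_{j+n}-\bc_j|\ge(Cn)^{-C}\qquad(n\ge1).
\end{equation}

\begin{lem}\label{l:crit}
There are vectors $\be_n=DH^n(\bc)\be_0=(e_n,e_{n-1})$ with $e_0=1$, and a linear form $\ell$ with $\ell(\be_1)=0$, all holomorphic in $b$, such that
\[
|e_{-n}|\le(Cn)^C,\qquad|e_n|\le(Cn)^C|b|^n\qquad(n\ge1).
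\]
For $2m<n\le8m$,
\begin{equation}\label{e:ell}
DH^{n-1}(\bc_1)=f^m_n\otimes\ell+O(\eps_m^\kappa),\qquad f_n^m=(\gamma_m\circ g_m^{n-m-1})'(c_1).
\end{equation}
At $b=0$ we have $\ell=dx$ and $e_{-n}=1/(p^n)'(c_{-n})$.
\end{lem}

\begin{proof}
For $|n|\le m$ put $\be_n^m=(\gamma_m\circ g_m^{n-m})'(c)$, using the inverse branches along $\partial D_{g_m}$. These vectors are $O((Cm)^C)$, and they change by $O(\eps_m^\kappa)$ when $m$ is doubled. Their limits $\be_n$ form a $DH$-orbit, which we normalize by $e_0=1$. Since $g_m'(c)=0$, we get $\be_{m+1}=O(\eps_m^\kappa)$.

By Lemmas~\ref{l:drift} and~\ref{l:shadow}, $|f_n^m|\ge(Cm)^{-C}$, and Lemma~\ref{l:attr} applies to the disks $\gamma_m\circ g_m^i$ near $c_1$. As $\bc_{m+1}=\gamma_m(c_1)+O(\eps_m^\kappa)$, differentiating its conclusion gives \eqref{e:ell} with $\ell$ replaced by
\[
\ell^m=\langle DH^{8m-1}(\bc_1)\,\cdot\,,f^m_{8m}\rangle/\langle f^m_{8m},f^m_{8m}\rangle .
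\]
Comparison at $n=8m$ shows that $\ell^{2m}=\ell^m+O(\eps_m^\kappa)$. The derivative $\partial\ell^m/\partial\bar b$ is a polynomially bounded multiple of $\det(DH^{8m-1}(\bc_1)\,\cdot\,,f^m_{8m})$, so it tends to $0$. Hence $\ell=\lim\ell^m$ is holomorphic. Taking $n=2m+1$ gives $\ell(\be_1)=0$.

Since $\ell$ is close to $dx$, the vectors $f_n=DH^{n-1}(\bc_1)(1,0)$ have norms between $(Cn)^{-C}$ and $(Cn)^C$. Also $\det(f_n,\be_n)=b^{n-1}$. So $\be_n=\mu_nf_n+O((Cn)^C|b|^{n-1})$ for some scalars $\mu_n$, and $\mu_{n+1}-\mu_n=O((Cn)^C|b|^{n-1})$. As $\mu_{m+1}\to0$, the bound on $e_n$ follows.
\end{proof}

If the Taylor series of $\Phi$ had radius of convergence greater than $1$, the vectors $\lambda^n\Phi'(\lambda^n)$ would form a $DH$-orbit bounded above and below. Their determinant with $\be_n$ is a constant times $b^n$, and letting $n\to-\infty$ shows that it vanishes. This contradicts $\be_n\to0$. So the radius is $1$, and $\Delta$ is the Siegel disk. This proves Theorem~\ref{B}.\qed

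\subsection{Most of the critical zone lies in the cylinder}\label{s:zone}
Define affine coordinates $(s,w)$ by $z=\bc+s\be_0-(0,w/b)$. Then
\begin{equation}\label{e:sw}
H(z)=\bc_1+s\be_1+(w+s^2,0),
\end{equation}
and $|w|\le C|b|$ on $2V$. The \emph{critical zone} is
\[
\cZ=\{z\in V:\ |s|\le|w|^{1/2+\nu}\}.
\]
A point $z\in\cZ$ is \emph{trapped} if $z\in\Omega$ and $\dist(H^nz,\Delta)\le|w|^{\kappa_0}$ for all $n\ge1$. Here $\kappa_0$ is a small constant, fixed in the next proof.

We shall choose the approximation according to the scale. For $\delta\le\delta_0:=\beta_0^{1/A}$, let $m(\delta)$ be the least power of two with $\beta_0^m\le\delta^A$. Thus
\begin{equation}\label{e:m}
m(\delta)\le2A\,\frac{\log(1/\delta)}{\log(1/\beta_0)} .
\end{equation}
At scale $\delta$ we write $g,\gamma$ for the maps of index $m(\delta)$, and $Q$ for a fixed power of $\log(1/\delta)$. We call a quantity \emph{negligible} if it is $O(\delta^{\kappa A})$. It remains so after multiplication by a power of $1/\delta$ chosen before $A$. Lemmas~\ref{l:exp} and~\ref{l:shadow} and statement \eqref{e:tube} give:
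\begin{equation}\label{e:fall}
\parbox{.84\textwidth}{let $B$ be a $\delta^C$-captured disk, whose orbit stays in $N(\delta^\kappa)$ if $m>1$, and let $\zeta\in\frac12B$. A point negligibly close to $\gamma(g^i\zeta)$, $i\ge0$, lies in $\Omega$. Its orbit stays negligibly close to the $\gamma$-image of the orbit of $\zeta$ or to $\Delta$.}
\end{equation}

\begin{prop}\label{p:targets}
There is $\omega\in(0,\nu)$, depending only on $\theta$, with the following property. For $r<\beta_1^{1/2}$ and $r^\omega\le\rho\le1$ there is a family of at most $C\rho^{\omega-2}\log(1/r)$ zero-free holomorphic functions $a$ on $\{|b|<\beta_1\}$, called \emph{targets}, such that:
\begin{itemize}
\item $|a'/a|\le C\beta_0^{-1}\log(1/r)$;
\item if $z\in\cZ$ is not trapped and $r^2\le|w|\le r$, then $|w/a(b)-1|\le\rho$ for some target $a$.
\end{itemize}
\end{prop}

\begin{proof}
Work at scale $\delta=r^2$. Apply Lemma~\ref{l:attr} to the disks $t\mapsto\gamma(g^i(c_1+t))$, $i\le L=8m+A$, and put $\Pi=\pi\circ H^m$. This function is holomorphic and bounded on $B(\bc_1,1/Q)$. Up to negligible errors, $\Pi(\bc_1)=0$ and $d\Pi(\bc_1)=\ell$, and for $z$ as in the statement
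\[
H^{1+m+L}z=\gamma\big(g^L(c_1+\Pi(Hz))\big).
\]
By \eqref{e:sw}, $\Pi(Hz)=\ell(1,0)\,w\,(1+O(r^\nu))$.

Let $X$ be the union of $\overline D$ and the disks $\frac12B$, where $B$ is $r^C$-captured by $p$ with orbit in $N(r^\kappa)$. By Proposition~\ref{p:kam}, the maps $\varphi_m|_X$ form a holomorphic motion over $\{|b|<\beta_0/2\}$. Extend it to a motion $M_b$ of $\C$ \cite{Sl}. For $|b|<\beta_1$ its dilatation is as close to $1$ as we wish.

Let $v=p(-\lambda/2)$, so that $M_b(v)=c_1$, and put $x=M_b^{-1}(c_1+\Pi(Hz))$. Then $r^3<|x-v|<r^{1/2}$. If $x\in X\setminus\partial D$ lies in one of the disks $\frac12B$, then $z$ is trapped by \eqref{e:fall}, for a suitable $\kappa_0$.

On an annulus $|x-v|\asymp d$, Lemma~\ref{l:capture} says that the complement of these disks is uniformly porous on all scales between $d^{1+\eta}$ and $d$. By the usual subdivision of squares, it is covered by $C\rho_1^{2\omega-2}$ disks of radius $\rho_1d$ whenever $\rho_1\ge d^\eta$, provided $\omega$ is small. Take $\rho_1=\kappa\rho^{1+\omega/2}$. For each center $x_i$, in each of the $O(\log(1/r))$ annuli, define
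\[
a(b)=\big(M_b(x_i)-M_b(v)\big)/\ell(1,0).
\]
The second property follows from the H\"older distortion estimate for $M_b$. The first holds because $|\log|a||\le C\log(1/r)$ on $\{|b|<\kappa\beta_0\}$.
\end{proof}

\section{Most Jacobians are tame}\label{s:tame}

\begin{defn}\label{d:tame}
For $z\in\cZ\setminus\{\bc\}$ put $k(z)=\log|w|/\log|b|$. The point $z$ \emph{has a long past} if $H^{-j}z\in V$ for all $0\le j\le1.1\,k(z)+5$. The parameter $b$ is \emph{tame} if every point with a long past is of the form $H^nz'$, with $n\ge0$ and $z'$ trapped.
\end{defn}

\subsection{Folding takes place in the critical zone}
For an orbit $z_j=(x_j,x_{j-1})$ put $d_j=x_j-\hat c_j$. If a sequence satisfies $\xi_{j+1}=(P'(\hat c_j)+q_j)\xi_j-b\xi_{j-1}$, then its Wronskian $W_j(\xi)=e_j\xi_{j+1}-e_{j+1}\xi_j$ satisfies
\begin{equation}\label{e:wr}
W_j=bW_{j-1}+q_je_j\xi_j .
\end{equation}
We use this in three cases:
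\begin{itemize}
\item $\xi_j=d_j$, with $q_j=d_j$; here $d_0=s$ and $bW_{-1}(d)=w$;
\item $(\xi_j,\xi_{j-1})$ is a $DH$-orbit of tangent vectors, with $q_j=2d_j$;
\item $\xi_j$ is the difference between another orbit and $x_j$, with $q_j=2d_j+\xi_j$.
\end{itemize}

\begin{lem}\label{l:back}
Let $z_0$ and $z_0'$ have coordinates $(s,w)$ and $(0,w')$. As long as both backward orbits stay in $2V$,
\[
|x_{-j}-x'_{-j}-se_{-j}|\le(C/|b|)^j\big(|w-w'|+|s|^2+|sw'|\big).
\]
In particular, if $z_{-j}\in2V$ for $0\le j<I$, then
\begin{equation}\label{e:sum}
\sum_{1\le j<I}(C|b|/\tau)^j|d_{-j}|\le\tfrac1{10}\big(|w|^{3/4}+|s|\big).
\end{equation}
\end{lem}

\begin{proof}
Put $y_j=d_j-d_j'-se_j$. Then $y_0=0$, $|y_{-1}|=|w-w'|/|b|$, and
\[
by_{j-1}=P'(\hat c_j)y_j-y_{j+1}+d_j^2-d_j'^2 .
\]
As the orbits are bounded, $|d_j^2-d_j'^2|\le C|y_j|+|se_j|^2+2|se_jd_j'|$. Also $|d'_{-j}|\le(C/|b|)^j|w'|$. The first claim follows by induction.

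Taking $z_0'=\bc$ and using that $d_{-j}$ is bounded, we get
\[
|d_{-j}|\le C^j|s|+C\big((C/|b|)^j(|w|+|s|^2)\big)^{3/4}.
\]
This gives \eqref{e:sum}, since $|b|^{1/4}\ll\tau$.
\end{proof}

\begin{lem}\label{l:zone}
Let $l\ge1$ and $1\le I\le\infty$, and suppose that $z_j\in2V$ for $-I<j<l$. Suppose that an orbit of tangent vectors satisfies $\xi_0\ne0$ and $|\xi_j|\le\tau^j|\xi_0|$ for $-I\le j\le l$. Then the coordinates of $z_0$ satisfy
\[
|s|\le|w|^{3/4}+(C\tau)^l+(C|b|/\tau)^I .
\]
\end{lem}

\begin{proof}
Normalize $\xi_0=1$. By \eqref{e:wr},
\[
2\sum_{-I<j<l}b^{-j}d_je_j\xi_j=b^{1-l}W_{l-1}-b^IW_{-I}.
\]
By Lemma~\ref{l:crit} the right side is at most $(C\tau)^l+(C|b|/\tau)^I$. The term $j=0$ equals $2s$. For $j>0$ we have $|d_j|\le C^j(|s|+|w|)$, so these terms add up to at most $C\tau(|s|+|w|)$. The terms with $j<0$ are bounded by \eqref{e:sum}.
\end{proof}

Suppose in addition that $z_0\in V\setminus\cZ$ and $(C|b|/\tau)^I\le|s|/4$. Then $|w|^{3/4}\le|s|/4$, so
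\begin{equation}\label{e:gap}
0<|s|\le(C\tau)^l,\qquad|w|\le(C\tau)^{(2-4\nu)l},\qquad|z_l-\bc_l|\le(C\tau)^l .
\end{equation}

We now estimate the area of the non-tame parameters in $\mathbb A=\{\beta/2<|b|\le\beta\}$, where $\beta<\beta_1/2$. Let $\alpha_1>0$ be a small constant depending only on $\theta$.

\subsection{Shallow points}\label{s:shallow}
Suppose that $z$ has a long past, is not trapped, and has $k(z)\le2\beta^{-\alpha_1}$. Put $n_1=\lfloor k(z)\rfloor+3$ and $q=|b|^{-\nu/100}$. By the Schwarz lemma, $\hat c_j$ is within $C|b|/\beta_0$ of its value at $b=0$. So if $\alpha_1$ is small, then $|e_{-j}|\le q$ and $|P'(\hat c_{-j})|\ge2/q$ for $1\le j\le n_1+1$.

Let $n$ be the least $j\in[1,n_1]$ with $|d_{-j}|\ge|b|^{1/4}$, or $n=n_1$ if there is none. The equation
\begin{equation}\label{e:dj}
d_{-j}\,(P'(\hat c_{-j})+d_{-j})=d_{-j+1}+bd_{-j-1}
\end{equation}
gives $|d_{-j}|\le q(|d_{-j+1}|+|bd_{-j-1}|)$ for $1\le j<n$. Hence
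\[
|d_{-j}|\le(2q)^j|s|+C(2q|b|)^{n-j}\qquad(0\le j<n).
\]
By \eqref{e:wr},
\[
w=\sum_{j=1}^nb^je_{-j}d_{-j}^2+b^{n+1}W_{-n-1}=b^ne_{-n}d_{-n}^2+O(|s|^2+q^3|b|^{n+1}).
\]
Since $|s|^2\le|w|^{1+2\nu}$, we get $|w|\le Cq|b|^n$. Thus $n<n_1$, and so $|d_{-n}|\ge|b|^{1/4}$. It also follows that $(2q)^n|s|\le|b|^{1/2}$. Now \eqref{e:dj} with $j=n$ gives $d_{-n}=-P'(\hat c_{-n})+O(|b|^{1/4})$. Therefore
\[
w=Y_nb^n(1+O(\beta^\nu)),
\]
where $Y_n$ is the value of $e_{-n}P'(\hat c_{-n})^2$ at $b=0$. We have $q^{-3}\le|Y_n|\le Cq$.

Apply Proposition~\ref{p:targets} with $r=\beta^{3n/4}$ and $\rho=\beta^{\omega/2}$. On $\mathbb A$ each target is constant up to a factor $1+O(\beta^{1/2})$. So $|Y_nb^n/a(0)-1|\le C\rho$ for some target, which confines $b$ to a set of area $C\beta^2\rho^2$. Summing over targets and over $n\le3\beta^{-\alpha_1}$ gives area $O(\beta^{2+\omega^2/2-3\alpha_1})$. This is $O(\beta^{2+\alpha_1})$ if $\alpha_1$ is small.

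\subsection{Deep points}
Now suppose that $z$ has a long past and $k(z)>2\beta^{-\alpha_1}$. Fix a large constant $C_1$, and let $k$ be the largest integer with $|w|\le|b|^kk^{-C_1}$. Then $\beta^{-\alpha_1}\le k\le k(z)$, and $\sigma_0=w/b^k$ satisfies $k^{-C_2}\le|\sigma_0|\le k^{-C_1}$ for a constant $C_2$.

Let $X_j(b,\sigma)$ be the first coordinate of $H^{-j}$ at the point $(s,w)=(0,b^k\sigma)$. By \eqref{e:lip}, $\|DH^{-j}\|\le k^C|b|^{-j}$ on $\partial\Delta$ for $j\le k$. Let $\beta/4<|b|<2\beta$ and $|\sigma|\le k^{-C_1/2}$. Induction on $j<k$ shows that the $j$-th backward iterate of this point is within $k^C|\sigma||b|^{k-1-j}$ of $\bc_{-j}$, since the quadratic terms contribute only $k^{3C}|\sigma|^2|b|^{k-j}$. At $\sigma=0$, the determinant of $\be_{1-k}$ with the $\sigma$-derivative of the last of these iterates has modulus $1$. By Cauchy's estimates, for $|\sigma|\le100k^{-C_1}$,
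\begin{equation}\label{e:linear}
|\partial_\sigma X_j|\le k^C|b|^{k-j}\quad(j\le k),\qquad|\partial_\sigma X_{k-1}|+|\partial_\sigma X_k|\ge k^{-C}.
\end{equation}

Put $L=\lceil C_3\log k/\log(1/\tau)\rceil$, with $C_3$ a large constant. On the same domain, for $j\le k+2L$,
\begin{equation}\label{e:M}
\log^+|X_j|\le M:=C4^L\log(1/\beta)\le k^{1/10},
\end{equation}
because $\tau$ is small in terms of $C_3$.

Let $z'$ be the point with coordinates $(0,w)$. By Lemma~\ref{l:back}, the backward orbits of $z$ and $z'$ stay $|b|^{\nu k}$-close for $k+2L$ steps. Let $n\in[0,k+2L]$ maximize $\tau^n|\partial_\sigma X_n(b,\sigma_0)|$. By \eqref{e:linear}, $n\ge k/2$.

\emph{Case 1: $n\le k+L$.} Apply Lemma~\ref{l:zone} at $z'_{-n}$, with $l=n$ and $I=L$. For any fixed constant $C_4$, the coordinates $(s_*,w_*)$ of $z_{-n}$ then satisfy
\[
|s_*|\le|w_*|^{3/4}+k^{-3C_4}.
\]
If $|w_*|\le k^{-2C_4}$, then $z_{1-n}$ is within $Ck^{-C_4}$ of $\bc_1$. By \eqref{e:lip}, $z_1$ is then within $k^{C-C_4}$ of $\bc_{n+1}$. As $z_1$ is exponentially close to $\bc_1$, this contradicts \eqref{e:sep} for large $C_4$.

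So $|w_*|>k^{-2C_4}$. Hence $z_{-n}\in\cZ$ and $k(z_{-n})\le\log k$. In particular $z_{-n}$ has a long past, and $k(z_{-n})\le k(z)/2$.

If $b$ is not tame, take a point with a long past that is not an iterate of a trapped point, and replace it by $z_{-n}$ as long as Case 1 occurs. This process stops at a non-trapped point that falls under \S\ref{s:shallow} or under the next case.

\emph{Case 2: $n>k+L$, and $z$ is not trapped.} Here $|\partial_\sigma X_n|\ge k^{C_3-C}$ and $|X_n|\le8$ at $(b,\sigma_0)$. Put $\rho=k^{-4/\omega}$ and $G=X_n^2-400$. By Landau's theorem on functions omitting two values, if $C_3$ is large then $G(b,\sigma)=0$ for some $\sigma$ with $|\sigma/\sigma_0-1|\le\rho$.

Apply Proposition~\ref{p:targets} with $r=\beta^k$. We obtain a point $(b,\sigma)$ of the curve $\Sigma=\{G=0\}$ and a target $a$ such that
\[
\tfrac12k^{-C_2}\le|\sigma|\le2k^{-C_1},\qquad|u-1|\le3\rho,\quad\text{where }u=b^k\sigma/a(b).
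\]
Singular points and vertical components of $\Sigma$ account for only countably many $b$. Elsewhere on $\Sigma$,
\[
\frac{du}u-\frac{d\sigma}\sigma=\Big(k-\frac{ba'}a\Big)\frac{db}b,\qquad\Big|\frac{ba'}{a}\Big|\le\frac k2 .
\]
So at each point one of $|du/u|$, $|d\sigma/\sigma|$ is at least $\frac k4|db/b|$. The area of the parameters in question is therefore at most
\begin{equation}\label{e:area}
\frac{C\beta^2}{k^2}\Big(\int_\Sigma\Big|\frac{d\sigma}\sigma\Big|^2+\sum_a\int_{\Sigma\cap\{|u-1|\le3\rho\}}|du|^2\Big),
\end{equation}
where the integrals are taken over the stated ranges of $b$ and $\sigma$.

Fix $b_*\in\mathbb A$. By Jensen's formula and \eqref{e:M}, the function $G(\cdot,\sigma)$ has at most $C(CM-\log|G(b_*,\sigma)|)$ zeros in $\mathbb A$. Since $|G(b_*,0)|\ge1$, the mean of this bound over each circle $|\sigma|=\mathrm{const}$ is at most $CM$. So the first integral is at most $CM\log k$.

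For the other integrals, cover $\mathbb A$ by $Ck^2$ disks of radius $\beta/(100k)$. On each doubled disk, $a(b)b^{-k}$ varies by a factor of at most $2$. Consider a disk that contributes, with center $b_*$, and put $\sigma_*=a(b_*)b_*^{-k}$. For fixed $u$, the function $G(b,ua(b)b^{-k})$ has at most $C(CM-\log|G(b_*,u\sigma_*)|)$ zeros in this disk. The function $G(b_*,\cdot)$ has at most $CM$ zeros in $\{|\sigma|<50k^{-C_1}\}$. Factoring them out shows that the mean of this bound over $|u-1|\le3\rho$ is at most $CM\log k$. So each target contributes at most $Ck^2\rho^2M\log k$.

There are at most $C\rho^{\omega-2}k\log(1/\beta)$ targets, and $\rho^\omega=k^{-4}$. Hence \eqref{e:area} is $O(\beta^2k^{-9/5})$. Summing over the $L$ values of $n$ and over $k\ge\beta^{-\alpha_1}$ gives $O(\beta^{2+\alpha_1/2})$.

Together with \S\ref{s:shallow}, and after summing over dyadic annuli, this proves the abundance of tame parameters with $\alpha=\alpha_1/2$.\qed

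\section{Proof of Theorem C}

Fix a tame $b$ with $|b|<\beta_1$. Then
\begin{equation}\label{e:tame}
\cZ\cap K^-\subset\Omega\cup\{\bc\}.
\end{equation}
Given an orbit of tangent vectors $v_n=(\xi_n,\xi_{n-1})$, we call $n$ a \emph{record} if $\tau^{-n}|\xi_n|\ge\tau^{-j}|\xi_j|$ for all $j\le n$.

Let $\cW$ be the unstable manifold of the second fixed point of $H$, which is a saddle, and let $\Psi:\C\to\cW$ be its linearizing parametrization. The coordinates of $\Psi$ are transcendental entire functions of finite order. By the Denjoy--Carleman--Ahlfors theorem they have finitely many asymptotic values. Tangent vectors to $\cW$ tend to $0$ in the past, so every time is preceded by a last record.

\subsection{The Julia set is connected}
Let $f$ be the first coordinate of $\Psi$. We claim that $f'\ne0$ where $|f|>4$.

Take an orbit of nonzero tangent vectors to $\cW$, and let $n$ be the first time with $z_n\notin V$. Suppose that the last record up to time $n$ is $n-l$, with $l\ge1$. The orbit escapes, so $z_{n-l}\notin\cZ$ by \eqref{e:tame}. Then \eqref{e:gap} gives $|z_n-\bc_l|\le(C\tau)^l$, which is impossible. So $n$ is a record, and $|\xi_n|\ge\tau|\xi_{n-1}|$. From then on $|\xi_{j+1}|\ge(|P'(x_j)|-|b|/\tau)|\xi_j|\ge|\xi_j|>0$. This proves the claim.

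Thus $f$ is a covering over $\{|x|>R\}$ for some $R>4$. Suppose that a Jordan curve in $\cW\setminus K^+$ surrounds a point of $K^+$. A high iterate of this curve surrounds a bounded component of $\{|f|<2R\}$. The boundary of that component lies in a finite covering of $\{|x|>R\}$, which forces $f$ to be a polynomial. This is a contradiction.

So all components of $\cW\setminus K^+$ are simply connected. By \cite[Theorems 0.1 and 0.2]{BS6}, a dissipative H\'enon map with this property has a connected Julia set. This proves (I).

\subsection{Small disks meet the Siegel cylinder}
Consider a holomorphic family of orbits $z_n(t)=(x_n(t),x_{n-1}(t))$, $|t|<\varrho_*$, and put $z_n=z_n(0)$ and $\xi_n=x_n'(0)$. We call it a \emph{test disk} if all $z_n$ lie in $V\setminus(\Omega\cup\cZ)$ and one of the following holds:
\begin{itemize}
\item[(a)] $n\ge0$, $z_0(t)=z_0+(t,0)$, and $|s(z_n)|>|b|^{0.99(n+1)}$ for all $n$;
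\item[(b)] $n\in\mathbb Z$, the functions $\tau^{-n}x_n'(t)$, $n\le0$, are uniformly bounded, and $0$ is a record with $\xi_0\ne0$.
\end{itemize}
In both cases \eqref{e:gap} applies at a record $i\ge0$ followed by $l\ge1$ non-records, with $I=i+1$ or $I=\infty$. In particular there are infinitely many records.

\begin{prop}\label{p:test}
For every test disk there are arbitrarily small $\varrho$ such that $z_0(t)\in\Omega$ on a subset of $\{|t|<\varrho\}$ of area at least $\kappa\varrho^2$.
\end{prop}

\begin{proof}
Since we may decrease $\varrho_*$, one value of $\varrho$ suffices. We look for a time when the image of a subdisk is little distorted and not too small compared with its distance to $\partial\Delta$.

\emph{Step 1: markings.} For a sequence $y$ put $\|y\|_n=\sup_{j\le n}\tau^{n-j}|y_j|$, and let $M_n=\|\xi\|_n$. Let $\varrho_n$ be the largest $\varrho\le\varrho_*$ such that $\|x(t)-x(0)\|_n\le2M_n\varrho$ on $\{|t|<\varrho\}$, and put $S_n=M_n\varrho_n$. Smaller radii have the same property. By the Schwarz lemma, for $\Theta\ge1$,
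\begin{equation}\label{e:flat}
\|x(t)-x(0)\|_n\le\Theta M_n\varrho\ \text{ on }\{|t|<\varrho\}\quad\Longrightarrow\quad S_n\ge M_n\varrho/(2\Theta).
\end{equation}
If $i$ is the last record up to time $n$, then $M_n=\tau^{n-i}M_i$, and so $S_i\ge S_n$.

For $0<d\le10$ put $\delta=\min(d,\delta_0)$ and $m=m(\delta)$. Put $L=1$ if $m=1$, and $L=m+A$ otherwise. A pair $(n,d)$ with $n\ge0$ is a \emph{marking} if:
\begin{itemize}
\item $|v_{n+L}|\ge\delta^\nu M_n$;
\item $|z_n-\Phi(u)|\le d$ for some $|u|=1$;
\item in case $d<\delta_0$, this $u$ satisfies $|\lambda^iu-1|\ge(\log(1/d))^{-C_*}$ for $-m\le i\le\log(1/d)$.
\end{itemize}
Here $C_*$ is a large constant depending only on $\theta$. The \emph{score} of the marking is $\sigma=S_n/d>0$. If $n$ is a record, then $(n,10)$ is a marking.

For each marking there is a $Q$-Lipschitz holomorphic function $\pi$ on $B(z_n,2d)$, with values within $Qd$ of $\partial D_g$, such that $H^L-\gamma\circ\pi$ is negligible. For $m=1$ take $\pi=x$. For $m>1$ apply Lemmas~\ref{l:shadow}(a) and~\ref{l:attr} along the orbit of $h(\lambda^{-m}u)$, and compose with $g^L$. Put
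\[
\zeta_i=g^i(\pi(z_n)),\quad T_i=|(g^i)'(\zeta_0)|,\quad r_i=\dist(\zeta_i,\partial D_g),\quad a=d\pi(v_n).
\]
The first condition on a marking gives $\delta^{2\nu}M_n\le|a|\le\delta^{-\nu}M_n$.

\emph{Step 2: a score $\sigma\ge\delta^{\eta/2}$ suffices.} Choose $\varrho\le\varrho_n$ with $M_n\varrho=d\delta^{\eta/2}$. The function $\pi(z_n(t))-\zeta_0$ is bounded by $\delta^{-\nu}M_n\varrho$ on $\{|t|<\varrho\}$ and has derivative $a$ at $0$. So it has bounded distortion on $\{|t|<\kappa\delta^{3\nu}\varrho\}$. The image of this subdisk is comparable to a round disk about $\zeta_0$ of radius at least $d\delta^{\eta/2+6\nu}$.

By Lemma~\ref{l:capture}, the image contains a $\delta^C$-captured disk of comparable size. When $m=1$, we use here that $x_n$ is $\delta_0^2$-close to the filled Julia set of $p$; this holds because $z_n\in K^+\cap V$ and $\beta_1$ is small. Now \eqref{e:fall} gives the proposition.

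Suppose, then, that every marking has $\sigma<\delta^{\eta/2}$. Choose a marking $(n,d)$ whose score exceeds half the supremum of all scores. We shall reach a contradiction by finding a marking $(n',d')$ with
\begin{equation}\label{e:goal}
\sigma'\ge\min(2\sigma,\delta'^{\eta/2}).
\end{equation}
Below, $C_\tau$ denotes constants depending on $\theta$ and $\tau$. We fix $C_5\gg C_\tau$ and then $C_6\gg C_5$, both before $A$.

\emph{Step 3: following the one-dimensional orbit.} Let $j$ be the first index with $r_j\le\delta^\eta dT_j$ or $\zeta_j\in\overline{D_g}$. Before time $j$ we have $\Lambda\le\delta^{-2\eta}$. By Lemma~\ref{l:exp}, $j\le\delta^{-C}$ and $\delta^C\le T_i\le\delta^{-C}$ for $i\le j$. If $m>1$, then also $r_i\le C\delta^{2\eta}$.

So Lemma~\ref{l:shadow} applies. The map $H^{L+i}-\gamma\circ g^i\circ\pi$ and its derivative are negligible near $z_n$. For $m=1$ this also shows, inductively, that the $\zeta_i$ stay bounded. Since $z_n\notin\Omega$, statement \eqref{e:tube} gives $r_j\le\delta^\eta dT_j$ even if $\zeta_j\in D_g$.

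There are three cases.
\begin{itemize}
\item[(1)] $r_j\ge\delta^\nu$. Then $m=1$. We put $i=j$.
\end{itemize}
If $r_j<\delta^\nu$, consider the next $\log^3(1/\delta)$ iterates of $\zeta_j$. By Lemma~\ref{l:drift}, at most one point $\zeta_k$ of this stretch is within $(\log(1/\delta))^{-C}$ of $c$.
\begin{itemize}
\item[(2)] There is no such point, or $|\zeta_k-c|>\delta^{C_5}$. We choose an index $i$ in the stretch at distance at least $\frac15\log^3(1/\delta)$ from $k$ and from both ends.
\item[(3)] $|\zeta_k-c|\le\delta^{C_5}$.
\end{itemize}

\emph{Step 4: cases (1) and (2).} Lemma~\ref{l:shadow} applies throughout. Put
\[
n'=n+L+i,\qquad r=\max(r_i,\delta^{C_6}),\qquad T^*=\max_{i'\le i}\tau^{i-i'}T_{i'} .
\]
The inequality $\Lambda\ge\kappa$ gives $r\le C\delta^\eta dT_i$. On the disk $B(\zeta_0,\delta^\nu r/T_i)$ the maps $g^{i'}$, $i'\le i$, have bounded distortion. This follows from Koebe's theorem if $r=r_i$, and from summing the nonlinearities if $r=\delta^{C_6}$. Hence, for $\varrho=\min(\varrho_n,\delta^{2\nu}r/(T_iM_n))$,
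\[
\|x(t)-x(0)\|_{n'}\le\delta^{-2\nu}T^*M_n\varrho\qquad(|t|<\varrho).
\]

We also have $M_{n'}\ge\delta^{3\nu}T^*M_n$. In case (1) this holds because $|\gamma_1'|\ge1$. In case (2) it holds because $T^*\le QT_i$ and $|\gamma'(\zeta_i)|\ge1/Q$, by Lemmas~\ref{l:drift} and~\ref{l:shadow}(a). Now \eqref{e:flat} gives
\begin{equation}\label{e:gain}
S_{n'}\ge\delta^{11\nu}\min(T_iS_n,r)\ge\delta^{12\nu}\,r\min(\delta^{-\eta}\sigma,1).
\end{equation}

In case (1), replace $n'$ by the last record up to time $n'$, and take $d'=10$.

In case (2), take $d'=Qr$. The second and third conditions on a marking hold by the choice of $i$, if $C_*$ is large. The first holds because $M_{n'}\le Q|a|T_i$ and $|v_{n'+L'}|\ge|a|T_i/Q$.

In both cases $d'\le\delta^{-2\nu}r$ and $\delta'\le\delta^\eta$. As $\nu=\eta^2/100$, the bound \eqref{e:gain} implies \eqref{e:goal}.

\emph{Step 5: case (3).} Put $n_2=n+L+k+1$. By Lemma~\ref{l:shadow}(b), $|v_{n_2}|\le\delta^{C_5-C}M_n$. On the other hand $M_{n_2}\ge\delta^{C_\tau}M_n$. To see this, use $M_{i+1}\ge\tau M_i$ for the last $C\log(1/\delta)$ steps and Lemma~\ref{l:shadow}(a) before them. Between times $n$ and $n_2$, Lipschitz constants on a ball of radius $\delta^C$ are at most $\delta^{-C}$. So \eqref{e:flat} gives $S_{n_2}\ge\delta^{C_\tau}S_n$.

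Let $i\le n_2<i+l+1$ be consecutive records. Comparing $|\xi_{i+l+1}|$ with $|v_{n_2}|$ and with $M_{n_2}$ gives $(\tau/C)^{l+1}\le\delta^{C_5/2}$. Thus
\[
\tau^l\le\delta^{C_5/4},\qquad S_i\ge\delta^{C_\tau}\sigma .
\]

Put $S=\min(S_i,\tau^l)$, and restrict to $|t|<S/M_i$. Let $(s(t),w(t))$ be the coordinates of $z_i(t)$. They satisfy \eqref{e:gap} at $t=0$, and $|s(t)-s(0)|\le2S$. Apply \eqref{e:wr} to the differences $x_{i-j}(t)-x_{i-j}(0)$, which are at most $2S\tau^{-j}$. Together with \eqref{e:sum} this gives
\[
|w(t)-w(0)|\le CS\big(|w(0)|^{3/4}+|s(0)|+(C|b|/\tau)^I+S\big)\le S(C\tau)^l .
\]
Now use \eqref{e:sw}, the decay of $\be_j$, and the bound $C^j$ on the first two derivatives of $H^{j-1}$ near $\bc_1$. For $1\le j\le l+1$ we get
\begin{align*}
|x_{i+j}(t)-x_{i+j}(0)|&\le S\big((C|b|)^j+(C\tau)^l\big),\\
|z_{i+j}-\bc_j|&\le(C|b|)^{j-1}+(C\tau)^{(2-4\nu)l}.
\end{align*}

Put $d'=\tau^{(2-5\nu)l}$ and $n'=i+l+1-L'$. By \eqref{e:m}, $L'\le\nu l$. Since $\tau$ is small, $z_{n'}$ is within $d'$ of $\bc_{n'-i}$. The third condition on a marking holds because $n'-i>m'$ and $\theta$ is of bounded type. The first holds because $n'+L'$ is a record and $\tau^{L'}\ge d'^\nu$. So $(n',d')$ is a marking.

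We have $\|x(t)-x(0)\|_{n'}\le S\tau^{(1-2\nu)l}$ and $M_{n'}\ge\tau^lM_i$. By \eqref{e:flat}, $S_{n'}\ge S\tau^{(1+3\nu)l}$, so
\[
\sigma'\ge S\,\tau^{-(1-8\nu)l}.
\]
If $S=\tau^l$, then $\sigma'\ge d'^{5\nu}\ge d'^{\eta/2}$. If $S=S_i$, then $\sigma'\ge2\sigma$, because $C_5\gg C_\tau$. This gives \eqref{e:goal} and completes the proof.
\end{proof}

\subsection{The cylinder has full volume in $K^+$}

\begin{lem}\label{l:disk}
A holomorphic disk in $K^+$ that meets $\Omega$ is contained in $\Omega$.
\end{lem}

\begin{proof}
Let $O$ be a component of the part of the disk in $\Omega$. There is a holomorphic $u:O\to\D$ such that $H^n-\Phi(\lambda^nu)\to0$ on $O$. The iterates form a normal family on the disk. So for each $|\zeta|=1$ the map $\Phi(\zeta u)$ extends to a limit $G_\zeta$ of iterates on the whole disk, with values in $V$. The extension is unique, hence continuous in $\zeta$.

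The Fourier coefficients of $G_\zeta$ in $\zeta$ are uniformly bounded holomorphic maps. On $O$ they equal $\Phi_ku^k$, where $\Phi_k$ are the Taylor coefficients of $\Phi$. Taking $k=1$ shows that $u$ extends to the disk. Since $\Phi$ has radius of convergence $1$, we get $|u|\le1$, and so $|u|<1$. Thus $G_1$ takes values in $\Delta$, and the disk lies in $\Omega$.
\end{proof}

Let $Y$ be the set of centers $z_0$ of test disks of type (a). By Proposition~\ref{p:test}, no point of $Y$ is a density point of its horizontal slice of $Y$. So $Y$ has zero volume.

Now let $z\notin\Omega$ have its forward orbit in $V$, and let $n$ be large. If $z_n\in\cZ$, then $z_n$ does not have a long past, so $|w(z_n)|\le|b|^{0.9n}$. Hence, if $z_n\in\cZ$ or $|s(z_n)|\le|b|^{0.9n}$, then $z_n$ lies in the box
\[
|w|\le|b|^{0.9n},\qquad|s|\le|b|^{0.45n}.
\]
The $H^n$-preimage of this box has volume $O(|b|^{0.7n-2})$. By the Borel--Cantelli lemma, almost every such $z$ satisfies
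\begin{equation}\label{e:typical}
z_n\notin\cZ\quad\text{and}\quad|s(z_n)|>|b|^{0.9n}\qquad\text{for all }n\ge n_0 .
\end{equation}

We claim that \eqref{e:typical} forces the orbit to meet $Y$. Otherwise there are times $n_0<n_1<\cdots$, with differences $I_i=n_{i+1}-n_i$, such that $|s(z_{n_{i+1}-1})|\le|b|^{0.99I_i}$. Then $z_{n_{i+1}}$ is within $C|b|^{0.99I_i}$ of $\bc_1$. By \eqref{e:sep},
\[
(CI_{i+1})^{-C}\le C^{I_{i+1}}|b|^{0.99I_i}+C|b|^{0.99I_{i+1}} .
\]
As $|b|$ is small, $I_{i+1}\ge100I_i$. So eventually $I_i\ge0.95\,n_{i+1}$, contradicting \eqref{e:typical}.

It follows that $K^+\setminus\Omega$ has zero volume, which gives (III). Every ball in $K^+$ therefore meets $\Omega$, and lies in $\Omega$ by Lemma~\ref{l:disk}. This gives (II).

\subsection{Saddles are dense in the Julia set}
A periodic orbit other than the origin avoids $\Omega\cup\overline\Delta$. By \eqref{e:tame} it satisfies \eqref{e:typical}, so it meets $Y$. For each $\varrho_*$, the proof of Proposition~\ref{p:test} gives a marking with $M_n\varrho_*\ge d\delta^{\eta/2}$. Here $d$ is at least the distance from the orbit to $\partial\Delta$. So the derivatives along the orbit are unbounded. Since $|b|<1$, the orbit is a saddle.

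We use two known facts. First, $\cW$ is dense in $J^-$ \cite{BS2}. Second, the forward Green function $G^+$ is harmonic on every disk in $\cW$ that is disjoint from $J^*$ (\cite[\S9]{BLS}; see also \cite[\S5]{DL}).

Let $\mathcal A$ be the union of the forward orbits of the points of $\cZ\cap K^-$. By tameness, $\mathcal A$ lies in the union of the forward orbits of $\bc$ and of the trapped points in $K^-$. Those with $|w|\ge r$ lie in a compact subset of $\Omega$, by \eqref{e:tame}. The orbits of the others approach $\overline\Delta$ uniformly as $r\to0$. Hence $\overline{\mathcal A}\subset\Omega\cup\partial\Delta$.

Let $\mathcal P\subset\C^2$ be the finite set of limits of $\Psi$ along paths to infinity, and let $z\in J\setminus(\partial\Delta\cup\mathcal P)$. Take a ball about $z$ at positive distance from $\mathcal A\cup\overline\Delta\cup\mathcal P$. For a tangent vector $v$ to $\cW$ in this ball, let $-l$ be the last record up to time $0$. The orbit is outside $\cZ$ at that time, so \eqref{e:gap} bounds $l$ uniformly. Therefore $|DH^{-j}v|\le C(z)\tau^{-j}|v|$ for all $j\ge0$.

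Two vectors at $z$ with this property are parallel, because $|b|\ll\tau^2$. So in a smaller ball all tangent lines to $\cW$ are close to one line. Paths in that line lift to paths of bounded length in $\cW$, and these cannot go to infinity in $\cW$ because the ball avoids $\mathcal P$. Thus $\cW$ contains graphs of a fixed size through points tending to $z$. A subsequence converges to a holomorphic disk through $z$. A backward iterate of this disk is a test disk of type (b).

If $z\notin J^*$, we may take the ball disjoint from $J^*$. Then $G^+\ge0$ is harmonic on the limit disk and vanishes at $z$, so the disk lies in $K^+$. It meets $\Omega$ by Proposition~\ref{p:test}, and so $z\in\Omega$ by Lemma~\ref{l:disk}. This is impossible.

We have shown that $J\setminus(\partial\Delta\cup\mathcal P)\subset J^*$. Since $J$ is connected, it has no isolated points, so $J\setminus\partial\Delta\subset J^*$. Connectedness also forces $J^*$ to meet $\partial\Delta$. As $H$ is minimal on $\partial\Delta$, we conclude that $J=J^*$. This proves (IV), and with it Theorems~\ref{C} and~\ref{A}.\qed

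\end{document}
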